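# The divisor of the Selberg zeta function on Schottky space

Claude

*Autonomous unpublished manuscript*

## Contents

1. Introduction
2. The zeta function on Schottky space
3. The limit polynomials
4. Following a component to infinity
5. The components of the divisor
6. Resonances and cohomology

## 1. Introduction

Let $\Sigma$ be a compact oriented surface with nonempty boundary and Euler characteristic $1-r<0$. Let $\mathcal T$ be the Teichmüller space of complete hyperbolic metrics without cusps on the interior of $\Sigma$. It has dimension $3r-3$. A point of $\mathcal T$ is a surface $Y=\Gamma\backslash H^2$ of infinite area, where $\Gamma\subset \mathrm{PSL}(2,\mathbf R)$ is convex cocompact and free of rank $r$.

For a fixed group the zeros of the Selberg zeta function have a spectral and a cohomological description. In this paper we let the group vary. Apart from fixed zeros at the nonpositive integers, the zeros turn out to be generically simple. If $r\ge3$, they are all branches of one analytic function, the Hausdorff dimension of the limit set.

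### 1.1. *The Selberg zeta function.*

Let $\delta$ be the Hausdorff dimension of the limit set $\Lambda$ of $\Gamma$. For $\mathrm{Re}(s)>\delta$ set
$$Z(s):=\prod_{[g]}\prod_{k=0}^\infty\big(1-e^{-(s+k)l_g}\big),$$
where $[g]$ runs over the primitive conjugacy classes and $l_g$ is the translation length. This function extends to an entire function. Its largest real zero is $\delta$, and this zero is simple [2]. In the notation of Bunke and Olbrich [6] we have $Z(s)=Z_S(s-\frac12)$.

By [15] and [3], the order of $Z$ at $s$ is the multiplicity of $s$ as a resonance of $\Delta_Y$, increased by $(2j+1)(r-1)$ if $s=-j$, $j\in\mathbf N_0$. For the points $-j$ see also [9].

### 1.2. *Multiplicities and group cohomology.*

Patterson conjectured that the order of $Z_S$ at $\lambda$ is determined by the cohomology of $\Gamma$ with coefficients in the distribution vectors of a principal series representation which are supported on $\Lambda$. In [6] this is proved with two changes. Distributions become hyperfunctions, and the module $C^{-\omega}(\Lambda,V(\lambda))$ is replaced by a module of Taylor series of length at least $k(\lambda)$. The number $k(\lambda)$ measures the pole of the extension map $\mathrm{ext}$ at $\lambda$. See also [14]. Bunke and Olbrich expected that $k(\lambda)\le1$ for generic $\Gamma$ and most $\lambda$.

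This is a question about the multiplicities of resonances. Generic simplicity is known if the metric may be perturbed arbitrarily on a compact set [4]. In constant curvature there are only $3r-3$ parameters, and that argument does not apply. For self-adjoint problems one can instead follow an analytic eigenvalue branch into a degeneration, as in [11]. Resonances satisfy no variational principle, and a branch may escape to infinity. When all closed geodesics are long, the zeros near $s=0$ are described by the zeta function of a graph [18], [16], [12]. Because of the possible escape, this by itself says nothing about all the resonances of a given surface.

### 1.3. *The main result.*

We describe $\Gamma$ by the fixed points $x$ and the translation lengths $\ell$ of a system of Schottky generators. In subsection 2.1 we define a connected open set $\mathcal R$ of real parameters $\tau=(x,\ell)$ which maps onto $\mathcal T$, and a domain $\mathcal U\supset\mathcal R$ of complex Schottky parameters. The zeta function extends to a holomorphic function $Z(s,\tau)$ on $\mathbf C\times\mathcal U$. Put
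$$m_0:=r,\qquad m_j:=(2j+1)(r-1)\quad(j\ge1).$$
Let $\mathcal G(s)$ be an entire function with a zero of order $m_j$ at each $-j$ and no other zeros.

THEOREM 1.1. *The function $Z^*:=Z/\mathcal G$ is holomorphic on $\mathbf C\times\mathcal U$.*

(i) *The divisor of $Z^*$ is reduced and contains none of the hypersurfaces $\{s=-j\}$.*

(ii) *If $r\ge3$, then the divisor of $Z^*$ is irreducible.*

For $r=2$ every surface has an isometry inverting both generators, and such a symmetry factorizes $Z$ (compare [5]). This is the reason for the restriction in (ii).

Below, *generic* means outside a meagre subset of $\mathcal T$ of measure zero.

COROLLARY 1.2. *For generic $Y\in\mathcal T$ all resonances of $Y$ are simple. The zero of $Z$ at $-j$ has order $m_j$, and all other zeros are simple.*

COROLLARY 1.3. *Let $r\ge3$, and let $Y$ be generic. Then every nonzero resonance of $Y$ is obtained from the Hausdorff dimension $\delta$ by analytic continuation along a closed path in $\mathcal U$.*

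Thus the germ of the function $\delta$ at a single point of $\mathcal T$ determines the resonances of all surfaces of type $\Sigma$. The best-known analogue is the connectedness of the eigenvalues of the quartic oscillator, found by Bender and Wu [1] and proved in [8].

COROLLARY 1.4. *For generic $\Gamma$ we have $k(\lambda)\le1$ for every $\lambda\in\mathbf C$. Hence Patterson's formula, with hyperfunction coefficients, holds without Taylor series:*
$$\mathrm{ord}_{s=\lambda}Z_S(s)=-\sum_p(-1)^p\,p\,\dim H^p(\Gamma,C^{-\omega}(\Lambda,V(\lambda)))=\dim{}^\Gamma C^{-\omega}(\Lambda,V(\lambda)).$$

This confirms the expectation of [6] for surfaces. We do not treat higher dimensions.

### 1.4. *The method.*

The proof has three steps.

First we show that an irreducible component of the divisor cannot escape. As all lengths $\ell_a$ tend to infinity, it retains a zero in a bounded region (Section 4). The variational principle is replaced here by a positive superharmonic function. Subharmonic dependence of spectra on parameters is classical [17], and it was used for counting resonances in [7].

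Second, in this limit $Z$ is described near each line $\mathrm{Re}(s)=-n$ by an explicit polynomial (Sections 2 and 3). The polynomial for $n=0$ contains the graph zeta functions of [18], [16], [12]. Using complex lengths we move every component down to this polynomial, which is irreducible for $r\geq 3$.

Third, the branch $\delta$ needs a separate argument. We join it to the other zeros by making one generator nearly parabolic (subsection 5.3).

## 2. The zeta function on Schottky space

### 2.1. *Parameters.*

Let $\mathcal N:=\{\pm1,\dots,\pm r\}$. Choose $r$ disjoint arcs which cut $\Sigma$ into a disc. For each point of $\mathcal T$ their geodesic representatives give generators $g_\nu$, $\nu\in\mathcal N$, with $g_{-\nu}=g_\nu^{-1}$, and disjoint closed discs $D_\nu\subset\mathbf C$ centred on $\mathbf R$. The map $g_\nu$ sends the exterior of $D_{-\nu}$ onto the interior of $D_\nu$. We fix the order of the discs along $\mathbf R$. If $r\ge3$, we choose the arcs such that the axes of $g_1$ and $g_2$ do not cross. This is possible for the standard generators of $\pi_1(\Sigma)$.

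Let $x_\nu$ be the attracting fixed point and $\ell_\nu=\ell_{-\nu}$ the translation length of $g_\nu$. Then
$$t_\nu\circ g_\nu=e^{-\ell_\nu}t_\nu,\qquad t_\nu(y):=\frac{y-x_\nu}{y-x_{-\nu}}.\tag{1}$$
Let $\mathcal X\subset\mathbf R^{2r}$ be the convex set of configurations $x$ in the given order. Let $\mathcal R\subset\mathcal X\times\mathbf R_+^r$ be the open set of parameters for which discs as above exist. It is stable under increasing the $\ell_a$, and it contains $(x,\ell)$ for every $x$ once $\ell$ is large. Hence it is connected. The map $\mathcal R\to\mathcal T$ is a surjective submersion.

Formula (1) also makes sense for complex $(x,\ell)$. Consider the open set of parameters for which there are disjoint closed discs $D_\nu$, centred on $\mathbf R$ and in the given order, such that
$$x_\nu\in\mathrm{int}D_\nu,\qquad g_\nu(D_\mu)\subset\mathrm{int}D_\nu\quad(\mu\ne-\nu).$$
We define $\mathcal U$ to be the component of this set which contains $\mathcal R$. If $x\in\mathcal X$ and all $\mathrm{Re}(\ell_a)$ are large, then $(x,\ell)\in\mathcal U$.

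### 2.2. *The transfer operator.*

If $y,y'$ lie in different discs, let $[y-y']$ be the one of the numbers $\pm(y-y')$ which has positive real part. Its powers are taken with the principal branch. By (1),
$$g_\nu'(y)^s:=e^{-s\ell_\nu}[g_\nu y-x_{-\nu}]^{2s}[y-x_{-\nu}]^{-2s}\tag{2}$$
is a branch of the $s$-th power of $g'_\nu$ on $D_\mu$, $\mu\neq-\nu$. Write $g^*f:=(g')^s\,f\circ g$. The operator
$$(\mathcal L_sf)_{|D_\mu}:=\sum_{\nu\ne-\mu}g_\nu^*f$$
is of trace class on the Bergman space of the union of the discs. We set $Z(s,\tau):=\det(1-\mathcal L_s)$.

The trace of $\mathcal L_s^n$ is the sum of the terms $g'(y_g)^s/(1-g'(y_g))$ over the cyclically reduced words $g$ of length $n$, where $y_g$ is the attracting fixed point. So $Z$ does not depend on the discs and is holomorphic on $\mathbf C\times\mathcal U$. On $\mathcal R$ it is the Selberg zeta function ([10], [2, Ch. 15]). The trace formula also shows that $Z(\bar s,\bar\tau)=\overline{Z(s,\tau)}$, and that $Z\to1$ locally uniformly in $\tau$ as $s\to+\infty$ along $\mathbf R$.

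LEMMA 2.1. *For every $\tau$ the order of $Z(\cdot,\tau)$ at $-j$ is at least $m_j$. Thus $Z^*$ is holomorphic.*

*Proof.* At $s=-j$ the operators $g^*$ preserve the polynomials of degree at most $2j$. Take such polynomials $f_1,\dots,f_r$ with $\sum_a(g_a^*f_a-f_a)=0$. They form a space of dimension at least $m_j$, because the condition is empty for $j=0$. Put $f_{-a}:=-g_a^*f_a$. Then $\sum_\nu g_\nu^*f_\nu=0$ and $-g_{-\mu}^*f_{-\mu}=f_\mu$. Hence the function which equals $f_\nu$ on $D_\nu$ is fixed by $\mathcal L_{-j}$. The order of the determinant is at least the dimension of the kernel. $\square$

### 2.3. *Expansion for long generators.*

Fix $x\in\mathcal X$ and put $d_\nu:=[x_\nu-x_{-\nu}]$. The functions
$$e_{\nu,n}(y):=d_\nu^{\,s}\,[y-x_{-\nu}]^{-2s}\,t_\nu(y)^n,\qquad n\in\mathbf N_0,$$
are defined near $x_\mu$ for $\mu\ne-\nu$. They satisfy $g_\nu^*e_{\nu,n}=e^{-(s+n)\ell_\nu}e_{\nu,n}$. We define a matrix $A=A(s,x)$, indexed by $\mathcal N\times\mathbf N_0$, by expanding near $x_\mu$:
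$$e_{\nu,n}=\sum_{n'}A_{(\mu,n'),(\nu,n)}\,e_{\mu,n'}\quad(\mu\ne-\nu),\qquad A_{(-\nu,n'),(\nu,n)}:=0.$$
The blocks with $\mu=\nu$ are identity matrices. For $s$ in a compact set, Cauchy's estimate gives $|A_{(\mu,n'),(\nu,n)}|\le CR^{n+n'}$.

If all $\mathrm{Re}(\ell_a)$ are large, we may take $D_\nu=\{|t_\nu|\le\varrho\}$ with $\varrho$ small. Then $\mathcal L_s$ has the matrix $A\cdot\mathrm{diag}(e^{-(s+n)\ell_\nu})$, and
$$Z=\sum_I(-1)^{|I|}\det A_I\prod_{(\nu,n)\in I}e^{-(s+n)\ell_\nu}.\tag{3}$$
Here $A_I$ is the principal submatrix belonging to the finite set $I$.

We call $\mathbf n\in\mathbf N_0^r$ a *cell*, and write $\mathbf 1=(1,\dots,1)$. Put $I(\mathbf n):=\{(\nu,n)\mid n<n_{|\nu|}\}$, $c_{\mathbf n}(s):=\det A_{I(\mathbf n)}$, and
$$P_{\mathbf n}(s,z):=\sum_{I(\mathbf n)\subset I\subset I(\mathbf n+\mathbf 1)}(-1)^{|I|}\det A_I\prod_{(\nu,n)\in I\setminus I(\mathbf n)}z_{|\nu|}.$$
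This polynomial has degree at most two in each of $z_1,\dots,z_r$. We will use three facts which follow from the definition.

- Its corner coefficients, in which every exponent is $0$ or $2$, are functions $c_{\mathbf n'}$.
- If $n_b\ge1$, then $P_{\mathbf n}|_{z_b=0}$ is the coefficient of $z_b^2$ in $P_{\mathbf n-\mathbf e_b}$, where $\mathbf e_b$ is the $b$-th unit vector.
- If $c_{\mathbf n}\ne0$, then $P_{\mathbf n}=c_{\mathbf n}\det(1-Bz)$. Here $B$ is the Schur complement of $A_{I(\mathbf n)}$ in $A_{I(\mathbf n+\mathbf 1)}$, and $z$ stands for $\mathrm{diag}(z_{|\nu|})$.

LEMMA 2.2. *Let $s$ stay in a compact set, and let $\ell_*:=\min_a\mathrm{Re}(\ell_a)$ be large. Put $u_a:=(s+n_a)\ell_a$ and $z_a:=e^{-u_a}$. If $|\mathrm{Re}(u_a)|\le\frac23\mathrm{Re}(\ell_a)$ for all $a$, then*
$$Z=N_{\mathbf n}\Big(P_{\mathbf n}(s,z)+O\big(e^{-\ell_*/3}\textstyle\prod_a(1+|z_a|)^2\big)\Big),$$
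*where $N_{\mathbf n}:=\prod_{(\nu,n)\in I(\mathbf n)}e^{-(s+n)\ell_\nu}$.*

*Proof.* Divide (3) by $N_{\mathbf n}$. Every element of $I(\mathbf n)\setminus I$ contributes a factor of modulus at most $e^{-\ell_*/3}$. Every $(\nu,n)\in J:=I\setminus I(\mathbf n+\mathbf 1)$ contributes at most $e^{-(n-n_{|\nu|})\ell_*/3}$. Hadamard's inequality gives $|\det A_I|\le(C\sqrt{|I|})^{|I|}R^{2\sum_In}$. Since $\sum_J(n-n_{|\nu|})\ge|J|^2/4r$, the terms which do not occur in $P_{\mathbf n}$ add up to the stated error. $\square$

## 3. The limit polynomials

### 3.1. *Generic properties.*

We call a polynomial of bidegree $(2,2)$ in $(z_a,z_b)$ *coupled* if its zero set in $\mathbf P^1\times\mathbf P^1$ contains no line $z_a=\mathrm{const}$ and no line $z_b=\mathrm{const}$. This is a Zariski open condition.

PROPOSITION 3.1. *There is a residual set $\mathcal X_0\subset\mathcal X$ such that for $x\in\mathcal X_0$ the following holds for all $s$ outside a countable set.*

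(i) *All $c_{\mathbf n}(s)$ are nonzero.*

(ii) *For all $\mathbf n$ and $a\ne b$, the restriction of $P_{\mathbf n}(s,\cdot)$ to $\{z_c=0 \text{ for } c\ne a,b\}$ is coupled.*

(iii) *Every nonconstant factor of $P_{\mathbf n}(s,\cdot)$ has positive degree on every coordinate axis.*

(iv) *$P_{\mathbf 0}(s,\cdot)$ is squarefree. If $r\ge3$, it is irreducible and its restrictions to the hyperplanes $z_a=0$ are squarefree.*

*Proof.* Assertions (i) and (ii) are countably many Zariski open conditions on entries of $A$. These entries are entire in $s$, and for $s=2$ they are rational in $x$. So it suffices to check each condition at $s=2$ for one configuration of distinct points, in any order.

If $x_c-x_{-c}\to0$, the entries linking $\pm c$ with the other indices are $O(d_c^2)$, while the block of $\pm c$ is the identity. Shrinking all pairs proves (i). Shrinking the pairs $c\ne a,b$ reduces (ii) to the case of two generators.

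In that case take $x_{\pm a}=\pm\eta$ and $x_{\pm b}=\pm1$ with $\eta$ small. The symmetry $y\mapsto-y$ splits $A$ into two blocks $\left(\begin{smallmatrix}1&K^\pm\\L^\pm&1\end{smallmatrix}\right)$. The columns of $K^\pm$ are the expansions of $e_{b,n}\pm e_{-b,n}$ at $x_a$. With $t=t_a$ we have
$$y=\eta\frac{1+t}{1-t},\qquad e_{a,0}=\frac{(1-t)^4}{4\eta^2},\qquad e_{\pm b,n}=4(-1)^n\big(1\mp(2n+4)y+\dots\big).$$
To leading order, $(e_{b,n}\pm e_{-b,n})/e_{a,0}$ is therefore a nonzero multiple of $\eta^2(1-t)^{-4}$ or of $\eta^3(1+t)(1-t)^{-5}$. So every entry of $K^+$ has exact order $\eta^2$, and every entry of $K^-$ has exact order $\eta^3$. The map $y\mapsto\eta/y$ exchanges the generators and gives the same statement for $L^\pm$.

In each block the Schur complement $B$ is a $2\times2$ matrix. Its diagonal entries are close to $1$. Its off-diagonal entries differ from entries of $K^\pm$ and $L^\pm$ by $O(\eta^6)$, so they are nonzero. Hence $P_{\mathbf n}$ is, up to a constant, a product of two irreducible bilinear polynomials
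$$(1-B_{aa}z_a)(1-B_{bb}z_b)-B_{ab}B_{ba}z_az_b.$$
This proves (ii).

By (i), $P_{\mathbf n}$ has degree two on the $z_a$-axis. So each of its factors attains its degree in $z_a$ on that axis. A factor depending on $z_a$ but not on $z_b$ would contradict (ii). This gives (iii).

For (iv) put $\gamma_a:=z_a/(1-z_a)$. For $\mu\neq-\nu$ we have $A_{(\mu,0),(\nu,0)}=(d_\mu d_\nu)^s|x_\mu-x_{-\nu}|^{-2s}$. Eliminating all indices except $\pm1$ gives
$$P_{\mathbf 0}\prod_a(1-z_a)^{-2}=\Delta\cdot\det(1-\gamma_1H).$$
Here $\Delta=1+O(\gamma)$ and the $2\times2$ matrix $H=\sum_{b\ge2}\gamma_bH_b+O(\gamma^2)$ do not depend on $\gamma_1$. The matrix $H_b$ is the product of the blocks of $A$ linking $\pm1$ with $\pm b$. Its diagonal entries are equal, and its off-diagonal entries are $2\beta_b^\pm$, where
$$\beta_b^\pm=(d_1d_b)^{2s}\,|(x_{\pm1}-x_b)(x_{\pm1}-x_{-b})|^{-2s}.$$
So the discriminant with respect to $\gamma_1$ has the lowest term
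$$16\Big(\sum_b\beta_b^+\gamma_b\Big)\Big(\sum_b\beta_b^-\gamma_b\Big).$$
This term is nonzero. If $r\ge3$, it is not a square for generic $(s,x)$. By (iii) every factor depends on $z_1$, so $P_{\mathbf 0}$ is squarefree, and it is irreducible if $r\ge3$. Finally, $P_{\mathbf 0}|_{z_a=0}$ is the polynomial $P_{\mathbf 0}$ of the remaining $r-1$ generators. $\square$

Let $\mathbf H$ denote the upper half-plane.

COROLLARY 3.2. *Let $x\in\mathcal X_0$. The divisor of $P_{\mathbf 0}(s,e^{-u})$ in $\mathbf H\times\mathbf C^r$ is reduced. If $r\ge3$, it is irreducible.*

*Proof.* Since $P_{\mathbf 0}(s,0)=1$, there is no component $\{s=\mathrm{const}\}$. So by 3.1 (iv) the divisor of $P_{\mathbf 0}$ in $\mathbf H\times(\mathbf C^*)^r$ is reduced, and irreducible for $r\ge3$.

In the latter case its closure meets $\{z_a=0\}$ transversally at a point whose other coordinates are nonzero. A small loop there winds once around $z_a=0$ and around no other coordinate hyperplane. Hence the fundamental group of the regular part maps onto $\mathbf Z^r$, and the preimage under $u\mapsto e^{-u}$ is irreducible. $\square$

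### 3.2. *The negative real axis.*

The results of this subsection hold for every $x\in\mathcal X$. They rest on the conditional definiteness of the kernels $|y-y'|^{m}$, which is familiar from interpolation theory [13].

Let $j\ge1$, and let $W$ be the $2rj$-dimensional space of distributions of order less than $j$ supported on the points $x_\nu$. For $\mathrm{Re}(s)<1-j$ the kernel $|y-y'|^{-2s}$ is of class $C^{2j-2}$, and its derivatives up to this order vanish on the diagonal. It defines a symmetric bilinear form $K_s$ on $W$.

The functions $e_{\nu,n}$, $n<j$, span the same space as the first $j$ derivatives $\partial_{y'}^n|y-y'|^{-2s}$ at $y'=x_{-\nu}$. The first $j$ coefficients of an expansion at $x_\mu$ form a basis of the part of $W$ supported at $x_\mu$. Therefore $A_{I(j\mathbf 1)}$ is the matrix of $K_s$ with respect to two bases which depend holomorphically on $s$.

LEMMA 3.3. *If $-j<s<-j+1$, then $c_{j\mathbf 1}(s)\ne0$.*

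*Proof.* If $T\in W$ annihilates the polynomials of degree less than $j$, then $K_s(T,\bar T)$ is a fixed nonzero real multiple of the convergent integral $\int|\hat T(\xi)|^2|\xi|^{2s-1}d\xi$. So $K_s$ is definite on a subspace of codimension $j$.

On the distributions supported at $x_{\pm1}$ the form is nondegenerate, because the corresponding block of $A$ is the identity. Each of the two points carries an isotropic subspace of dimension $j$, so the signature there is $(j,j)$. Thus $K_s$ has at least $2rj-j$ squares of one sign and at least $j$ of the other. It is nondegenerate. $\square$

LEMMA 3.4. *For $j\ge0$ we have $P_{j\mathbf 1}(-j+\epsilon,z)=\epsilon^{m_j-r}J(\epsilon,z)$, where $J$ is holomorphic near $\epsilon=0$. Up to a nonzero constant,*
$$J(0,z)=\prod_a(1-z_a^2)\quad(j\ge1),\qquad J(0,z)=\prod_a(1-z_a^2)\cdot\Big(1-r+\sum_a\frac{1-z_a}{1+z_a}\Big)\quad(j=0).$$

*Proof.* Let $\Pi$ be the matrix on $I((j+1)\mathbf 1)$ which exchanges $(\nu,j)$ with $(-\nu,j)$ and vanishes elsewhere. For $j=0$ all entries of $A+\Pi$ at $s=0$ equal $1$, and the formula follows.

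Let $j\ge1$. A nonzero polynomial of degree at most $2j$ cannot vanish to order $j$ at four points. Hence the form $K_{-j}$, which has the kernel $(y-y')^{2j}$, has rank $2j+1$. Its radical consists of the $T\in W$ which annihilate all polynomials of degree at most $2j$. It has dimension $2rj-2j-1=m_j-r$.

On the radical, $\partial_sK_s$ has the kernel $-2(y-y')^{2j}\log|y-y'|$. It is a nonzero multiple of $\int|\hat T|^2|\xi|^{-2j-1}d\xi$, so it is definite. Therefore $c_{j\mathbf 1}$ vanishes at $-j$ to order exactly $m_j-r$, and $A_{I(j\mathbf 1)}^{-1}=O(1/\epsilon)$.

At $s=-j$ the functions $e_{\nu,n}$, $n\le j$, are polynomials of degree at most $2j$, and $e_{\nu,n}=e_{-\nu,2j-n}$. So $A+\Pi$, restricted to $I((j+1)\mathbf 1)$, is the matrix of their expansions at all points $x_\mu$, including $\mu=-\nu$. Its rank is at most $2j+1$, which is already the rank of its block $A_{I(j\mathbf 1)}$.

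Subtract suitable constant combinations of the rows and columns of this block from the remaining rows and columns. The Schur complement does not change, and the other three blocks of $A(-j+\epsilon)+\Pi$ become $O(\epsilon)$. Hence the Schur complement of $A+\Pi$ is $O(\epsilon)$. That of $A$ is $B=-\Pi+O(\epsilon)$, and $\det(1+\Pi z)=\prod_a(1-z_a^2)$. $\square$

## 4. Following a component to infinity

From now on $\mathcal V$ is an irreducible component of the divisor of $Z^*$, and $\mathrm{mult}(\mathcal V)$ is its multiplicity. The fibres $\mathcal V_\tau\subset\mathbf C$ are discrete.

### 4.1. *Two principles.*

LEMMA 4.1. *Consider a continuous family of closed holomorphic discs in $\mathbf C\times\mathcal U$, parametrized by an interval, such that $Z$ has no zero on their boundaries. If one of the discs meets $\mathcal V$, then all of them do.*

*Proof.* The intersection number with $\mathcal V$ is constant in the family. $\square$

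LEMMA 4.2. *Let $\Omega$ be a connected complex manifold. Let $\Phi_k$ be holomorphic maps into $\mathbf C\times\mathcal U$, defined near any given compact subset of $\Omega$ for large $k$. Suppose that $Z\circ\Phi_k$, divided by nowhere vanishing holomorphic functions, converges locally uniformly to $F\not\equiv0$. Suppose also that the sets $\Phi_k^{-1}(\mathcal V)$ accumulate at a point of $\Omega$.*

*Then a subsequence of the divisors $\Phi_k^*\mathcal V$ converges to an effective divisor $D\ne0$ with $\mathrm{mult}(\mathcal V)\,D\le\mathrm{div}F$. A holomorphic disc which meets $D$, and has no zero of $F$ on its boundary, meets $\Phi_k^{-1}(\mathcal V)$ for all large $k$ in this subsequence.*

*Proof.* Locally $\Phi_k^*\mathcal V$ is the divisor of a monic polynomial in one coordinate. Its $\mathrm{mult}(\mathcal V)$-th power divides the Weierstrass polynomial of $Z\circ\Phi_k$. So its degree and its coefficients are bounded. Apply Montel's theorem, a diagonal argument and Hurwitz's theorem. $\square$

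We call $D$ a *limit divisor* of $\mathcal V$.

### 4.2. *A component cannot escape.*

PROPOSITION 4.3. *There are $x\in\mathcal X_0$, $b\in\mathbf R^r$, real numbers $w_k\to+\infty$ and a convergent sequence $s_k\to s_\infty$ such that*
$$(s_k,x,w_k\mathbf 1+b)\in\mathcal V.$$
*Moreover $\mathrm{Re}(s_\infty)\le0$.*

*Proof.* We use the following observation twice. Let $\varphi(s,\tau)$ be pluriharmonic near $\mathcal V$, and suppose that it tends to $+\infty$ on $\mathcal V$ as $|s|\to\infty$, locally uniformly in $\tau$. Then
$$\psi(\tau):=\min_{s\in\mathcal V_\tau}\varphi(s,\tau),\qquad\min\emptyset:=+\infty,$$
is plurisuperharmonic or identically $+\infty$. Indeed, below any finite level it is locally the minimum of $\varphi$ over the sheets of a finite branched covering.

First let $\mathcal U'$ be a relatively compact subdomain of $\mathcal U$ over which $\mathcal V$ is not empty. Choose $s_0$ so large that $Z(s_0,\cdot)$ has no zero on $\mathcal U'$, and take $\varphi=\log|s-s_0|$. It follows that $\{\tau\mid\mathcal V_\tau=\emptyset\}$ is locally pluripolar. It is also closed. A nonempty open subset of $\mathcal R$ is not pluripolar, so $\mathcal V_\tau\ne\emptyset$ on an open dense subset of $\mathcal R$.

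Now let $x$ vary in a small open subset of $\mathcal X$. Let $\ell=w\mathbf 1+b$, where $b$ is real, $|b_a|<1$, and $\mathrm{Re}(w)$ is large. By (2), the norm of $\mathcal L_s$ on bounded functions is at most $e^{C(1+|s|)-\mathrm{Re}(sw)}$. Hence, for a sufficiently large constant $C$ and $\mathrm{Re}(w)>2C$,
$$Z=0\quad\Longrightarrow\quad\mathrm{Re}(sw)\le C(1+|s|).\tag{4}$$
Choose $x\in\mathcal X_0$, $b$ and a real $w_1>2C$ such that the fibre of $\mathcal V$ over $(x,w_1\mathbf 1+b)$ is not empty. Only $w$ varies from now on.

On the zero set, (4) gives $\mathrm{Re}(w(1-s))>-C|1-s|$. Therefore $s\neq1$ and
$$|\arg(w(1-s))|<\frac\pi2+\arcsin\frac C{|w|},\qquad|\arg w|<\frac\pi2-\arcsin\frac{2C}{|w|}.$$
It follows that $\varphi:=\mathrm{Re}\big(\sqrt w\,\sqrt{w(1-s)}\big)$ is positive there and tends to infinity with $|s|$. For real $w$ we have $\varphi\ge\frac12w|1-s|^{1/2}$. The corresponding function $\psi(w)$ is positive and superharmonic on the half-plane $\mathrm{Re}(w)>2C$, and $\psi(w_1)<\infty$.

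Suppose that there is no bounded sequence $s_k$ as required. Then $\psi(w)/w\to\infty$ along the real axis. Put $\zeta:=w-2C$. Given $K$, we have $\psi\ge KR$ on the ray $\zeta\ge R$ once $R$ is large. The function $\frac2\pi\mathrm{Re}\arcsin(\zeta/R)$ is the harmonic measure of this ray in the slit half-plane. The minimum principle gives
$$\psi(w_1)\ge KR\cdot\frac2\pi\arcsin\frac{w_1-2C}R\ge\frac2\pi K(w_1-2C).$$
This is impossible for large $K$. The last assertion follows from (4). $\square$

## 5. The components of the divisor

### 5.1. *Descent to the lowest cell.*

Fix $x\in\mathcal X_0$. For a cell $\mathbf n$ and $\mathbf m\in\mathbf N^r$ we define a chart
$$\Phi_{\mathbf n,\mathbf m}(s,u):=(s,x,\ell),\qquad\ell_a=\frac{u_a+2\pi im_a}{s+n_a}.$$
If $\min_am_a\to\infty$, then $\mathrm{Re}(\ell_a)\to\infty$ uniformly on compact subsets of $\mathbf H\times\mathbf C^r$. By Lemma 2.2, $(Z/N_{\mathbf n})\circ\Phi_{\mathbf n,\mathbf m}$ then converges to $P_{\mathbf n}(s,e^{-u})$.

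*Definition* 5.1. The component $\mathcal V$ *reaches the cell* $\mathbf n$ if the sets $\Phi_{\mathbf n,\mathbf m}^{-1}(\mathcal V)$ accumulate at a point of $\mathbf H\times\mathbf C^r$ along some sequence with $\min_a m_a\to\infty$.

Equivalently, $\mathcal V$ contains points $(s,x,\ell)$ with all $\mathrm{Re}(\ell_a)\to\infty$ for which $s$ and the numbers $z_a=e^{-(s+n_a)\ell_a}$ converge in $\mathbf H\times(\mathbf C^*)^r$.

LEMMA 5.2. *If $\mathcal V$ reaches some cell, then it reaches $\mathbf 0$.*

*Proof.* Suppose that $\mathcal V$ reaches $\mathbf n$, and that $n_b\ge1$. We show that it reaches $\mathbf n-\mathbf e_b$. The image of a limit divisor under $u\mapsto z=e^{-u}$ contains an irreducible component $C$ of $\{P_{\mathbf n}=0\}$.

The closure $\bar C$ in $\mathbf H\times\mathbf C^r$ contains a point with $z_b=0$ whose other coordinates $z'$ are nonzero. This is clear if $C=\{s=\mathrm{const}\}$. Otherwise choose $s$ as in Proposition 3.1 such that the fibre of $C$ is not empty. The fibre of $\bar C$ is the zero set of a factor of $P_{\mathbf n}(s,\cdot)$. By 3.1 (i) and (iii), the restriction of this factor to $z_b=0$ is nonconstant and has a nonzero constant term. So it has a zero with nonzero coordinates.

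The function $Q:=P_{\mathbf n}|_{z_b=0}$ is not identically zero. Take a small disc $\Delta$ in the variables $(s,z')$, centred at this point, with $Q\ne0$ on $\partial\Delta$. For a large constant $y$ the disc $\Delta\times\{z_b=e^{-y}\}$ meets $C$. By Lemma 4.2, a lift of it meets $\mathcal V$ in charts with $\min_a m_a\to\infty$.

Keep $\ell_a$ for $a\ne b$ as given by the chart, and deform the disc by
$$\ell_b=\frac{(1-2\theta)y+2\pi im_b}{s+n_b-\theta},\qquad0\le\theta\le1.$$
If $m_b$ is large, then
$$\begin{aligned}y\le\mathrm{Re}((s+n_b)\ell_b)&\le\tfrac23\mathrm{Re}(\ell_b)&&(\theta\le\tfrac12),\\-\tfrac23\mathrm{Re}(\ell_b)\le\mathrm{Re}((s+n_b-1)\ell_b)&\le-y&&(\theta\ge\tfrac12).\end{aligned}$$
Apply Lemma 2.2 to $\mathbf n$ in the first case and to $\mathbf n-\mathbf e_b$ in the second. In both cases $Z$ is a nonzero multiple of $Q+O(e^{-y})+o(1)$. So Lemma 4.1 applies, and the disc for $\theta=1$ shows that $\mathcal V$ reaches $\mathbf n-\mathbf e_b$. $\square$

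LEMMA 5.3. *If $\mathcal V$ reaches $\mathbf 0$, then $\mathrm{mult}(\mathcal V)=1$. If $r\ge3$, then at most one component reaches $\mathbf 0$.*

*Proof.* The first assertion follows from Lemma 4.2 and Corollary 3.2.

Let $r\ge3$. Fix a small disc transversal to the zero set of $P_{\mathbf 0}(s,e^{-u})$ at a regular point $p$. If $\min_a m_a$ is large, the image of this disc under $\Phi_{\mathbf 0,\mathbf m}$ contains exactly one zero of $Z$, and this zero is simple. It lies on a unique component $\mathcal V_{\mathbf m}$.

By Corollary 3.2 we can join $p$ to $p+2\pi i\mathbf e_a$ within the regular part of the zero set. Move the disc along this path. Lemma 4.1 gives $\mathcal V_{\mathbf m}=\mathcal V_{\mathbf m+\mathbf e_a}$ whenever $\min_a m_a$ is sufficiently large. So these components all coincide.

If $\mathcal V$ reaches $\mathbf 0$, its limit divisor is the whole irreducible divisor. Hence $\mathcal V=\mathcal V_{\mathbf m}$ for arbitrarily large $\mathbf m$. $\square$

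We need one more deformation. Let $\zeta\in\mathbf H$ satisfy $|\mathrm{Re}(\zeta)|\le\frac12$, and let $l>0$ and $0\le\theta\le1$. Then
$$u:=l\,(\theta\,\mathrm{Re}\,\zeta+i\,\mathrm{Im}\,\zeta)\quad\text{satisfies}\quad\mathrm{Re}(u/\zeta)\ge l\max(\theta,\sin^2\arg\zeta)\ge2|\mathrm{Re}(u)|.\tag{5}$$
Thus, starting from real lengths, we can shrink $\mathrm{Re}(u_a)$ without leaving the range of Lemma 2.2. This remains true if $s$ varies in a small disc while $u$ is kept fixed.

LEMMA 5.4. *If $s_\infty\in\mathbf H$ in Proposition 4.3, then $\mathcal V$ reaches a cell.*

*Proof.* Choose $j\ge0$ with $|\mathrm{Re}(s_\infty)+j|\le\frac12$. The numbers $u_a=(s_k+j)(w_k+b_a)$ differ from each other by bounded amounts. If their real parts are bounded along a subsequence, then $\mathcal V$ reaches $j\mathbf 1$.

Otherwise we may assume that the real parts all tend to $+\infty$ or all to $-\infty$. By Lemma 2.2, $s_\infty$ is then a zero of $c:=c_{j\mathbf 1}$ or of $c:=c_{(j+1)\mathbf 1}$, respectively. Take a small disc around $s_\infty$ with $c\ne0$ on its boundary. Consider the discs $s\mapsto(s,x,u/(s+j))$, and use (5) to shrink each $|\mathrm{Re}(u_a)|$ to a large constant $y$. Throughout this deformation $Z$ is a nonzero multiple of $c(s)+O(e^{-y})+o(1)$. By Lemma 4.1, $\mathcal V$ reaches $j\mathbf 1$. $\square$

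### 5.2. *Zeros near the integers.*

Fix $j\ge0$. Write $s=-j+\epsilon$ and $u_a=\epsilon\ell_a$. For small $\epsilon$ and bounded $\mathrm{Re}(u)$, Lemmas 2.2 and 3.4 give
$$\frac{Z}{N_{j\mathbf 1}\,\epsilon^{m_j-r}}=J(\epsilon,e^{-u})+O\big(|\epsilon|^{r-m_j}e^{-\ell_*/3}\big).\tag{6}$$

LEMMA 5.5. *Suppose that $\mathcal V$ contains points over $x$ with $\epsilon\to0$, $\arg\epsilon\to\frac\pi2$, $\mathrm{Re}(u)$ bounded, and $\mathrm{Im}(u_a)\to+\infty$ for all $a$. Then $\mathcal V$ reaches $j\mathbf 1$.*

*Proof.* We may assume that $u$ converges modulo $2\pi i\mathbf Z^r$. Take small discs of a fixed shape, centred at these points $u$, on whose boundaries $|J(0,e^{-u})|$ is bounded below. Such a bound persists for $J(\epsilon,e^{-u})$ if $|\epsilon|\le\epsilon_0$.

Increase $|\epsilon|$ to $\epsilon_0$, keeping $\arg\epsilon$ and the discs in $u$ fixed. Then $\ell_*\ge c\min_a\mathrm{Im}(u_a)/|\epsilon|$, so the error in (6) tends to zero uniformly. By Lemma 4.1, $\mathcal V$ contains points with $s\to-j+i\epsilon_0$, bounded $\mathrm{Re}(u)$ and $\ell_*\to\infty$. $\square$

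LEMMA 5.6. *Suppose that $\mathcal V$ contains points over $x$ with $\epsilon=i\eta_k$, $\eta_k\downarrow0$, for which $u$ converges in $\mathbf H^r$. Then $\mathrm{mult}(\mathcal V)=1$. If $r\ge3$, then $\mathcal V$ reaches $j\mathbf 1$.*

*Proof.* Use the charts $u\mapsto(-j+i\eta_k,x,u/i\eta_k)$ on $\mathbf H^r$. On compact sets the error in (6) is $O(e^{-c/\eta_k})$. We obtain a limit divisor $D$ contained in the divisor of $J(0,e^{-u})$. The latter is reduced, which proves the first assertion.

Let $r\ge3$. By Lemma 5.5 and a diagonal argument, it suffices to find points of $D$ with bounded real parts and with all imaginary parts arbitrarily large. By Lemma 3.4, a component of $D$ is either a hyperplane $\{u_a=\pi im\}$ or, for $j=0$, a component of
$$M:=\Big\{\sum_aT_a=r-1\Big\},\qquad T_a:=\tanh(u_a/2).$$

*Case 1: $D$ contains a component of $M$.* Choose a point of this component where all $T_a$ and all $T_a+T_b$ are finite and not real. Fix $a\ne b$, and vary only $u_a,u_b$, so that $\kappa:=T_a+T_b$ stays constant. As long as $T_a$ avoids the two disjoint segments $[-1,1]$ and $\kappa-[-1,1]$, neither $\mathrm{Im}(u_a)$ nor $\mathrm{Im}(u_b)$ meets $2\pi\mathbf Z$. So the point stays in $\mathbf H^r$.

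In this way move $T_a$ close to $-1$. There increase $\mathrm{Im}(u_a)$ by $2\pi$, which makes $T_b$ run through a small loop near $\kappa+1$. Then return along the same path. We have replaced $u$ by $u+2\pi i\mathbf e_a$ without leaving the component. Repeating this for all $a$ gives the required points.

*Case 2: $D$ contains a hyperplane $\{u_a=\pi im\}$.* Choose $b\ne a$, and fix generic values of $u_c$ for $c\ne a,b$. By 3.1 (ii), the resulting polynomial $J(\epsilon,z_a,z_b)$ is coupled for all small $\epsilon\ne0$.

For $\epsilon=0$ its zero set in $\mathbf P^1\times\mathbf P^1$ contains the line $z_a=(-1)^m$. By Lemma 3.4 this line meets the rest of the curve in two ordinary double points, both with $z_b\in\mathbf C^*$. Near each of them $J(\epsilon,\cdot)$ has a nondegenerate critical point. Its critical value depends holomorphically on $\epsilon$.

Suppose that both critical values vanish identically. Then the double points persist, and the line deforms to the graph $z_a=\rho(z_b)$ of a holomorphic function on $\mathbf P^1$. This function is constant, so the polynomial is not coupled. This is a contradiction.

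Hence one of the critical values has modulus at least $c|\epsilon|^K$ for some $c,K>0$. Lift the corresponding double point to $u_a=\pi im$ and any $u_b\in\mathbf H$. For large $k$ the left-hand side of (6) has a nonzero critical value there, because the error is $O(e^{-c/\eta_k})$. By the Morse lemma its zero set near the double point is a connected smooth curve, which converges to the union of the two branches. This curve meets $\mathcal V$, so it is contained in $\mathcal V$. Therefore $D$ also contains the second branch.

If the second branch belongs to $M$, we are in Case 1. Otherwise $D$ contains hyperplanes $\{u_b=\pi im'\}$ with $m'$ arbitrarily large, and on these the other coordinates are free. $\square$

### 5.3. *The Hausdorff dimension.*

The graph of $\delta$ over $\mathcal R$ is connected and consists of simple zeros. So it lies on a single component $\mathcal V_\delta$. This component has multiplicity one and is invariant under complex conjugation.

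PROPOSITION 5.7. *If $r\ge3$, then $\mathcal V_\delta$ reaches $\mathbf 0$ at every $x\in\mathcal X_0$.*

*Proof. Step 1: elimination of $g_1$.* Let $\mathcal R_1$ be the image of $\mathcal R$ under $(x,\ell)\mapsto p=(x,\ell_1)$. It is connected. Let $\mathcal P$ be a small connected complex neighbourhood of it, and put
$$\Omega:=\{\tfrac14<\mathrm{Re}(s)<\tfrac34,\ |\mathrm{Im}(s)|<1\}.$$
The block of $\mathcal L_s$ belonging to $D_1\cup D_{-1}$ has the eigenvalues $e^{-(s+n)\ell_1}$, which have modulus less than one. Summing the Neumann series we see that $Z$ is a nowhere vanishing multiple of $\det(1-\mathcal M_s)$, where $\mathcal M_s$ acts on the remaining discs.

If $\mathrm{Re}(\ell_2),\dots,\mathrm{Re}(\ell_r)$ are large, $\mathcal M_s$ has the matrix $A'\cdot\mathrm{diag}(e^{-(s+n)\ell_\nu})$. Here $A'$ is defined like $A$, with $e_{\nu,n}$ replaced by $\sum_{h\in\mathbf Z}(g_1^h)^*e_{\nu,n}$. The term $h=0$ is omitted at $x_{-\nu}$. Let $A'_0(s,p)$ be the $2\times2$ block with the indices $(\pm2,0)$.

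We put $\ell_3=\dots=\ell_r=L\in\mathbf R$ and $z:=e^{-s\ell_2}$. If $z$ stays bounded and $\mathrm{Re}(\ell_2),L\to\infty$, then the expansion (3) for $A'$ gives
$$\det(1-\mathcal M_s)\to\det(1-zA'_0(s,p)),\tag{7}$$
locally uniformly on $\Omega\times\mathcal P$.

*Step 2: a nearly parabolic generator.* A real Möbius change of coordinate does not change $Z$. Write $l:=\ell_1$, and choose the coordinate such that
$$g_1^h=\begin{pmatrix}C_h&S_h\\ \frac{l^2}4S_h&C_h\end{pmatrix},\qquad C_h=\cosh\frac{hl}2,\quad S_h=\frac2l\sinh\frac{hl}2.$$
As $l\to0$ this tends to the translation by $h$. Since the axes of $g_1$ and $g_2$ do not cross, we may take $\{x_2,x_{-2}\}=\{\pm\frac14\}$. We place the other points in the two gaps between $D_1$ and $D_{-1}$ as the order requires, keeping those in the inner gap fixed.

Put $\Theta:=\log(1/l)$ and $s=\frac12+\frac\omega{2\Theta}$, with $\omega$ in a compact set. For $y$ near $\pm\frac14$, $|\nu|=2$ and $h\ne0$ we have
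$$(g_1^h)^*e_{\nu,0}(y)=2^{-s}\big[C_h(y-x_{-\nu})+S_h(1-\tfrac{l^2}4yx_{-\nu})\big]^{-2s}=2^{-s}|S_h|^{-2s}\big(1+O(|h|^{-1}+l)\big).$$
The functions $t_\nu(g_1^hy)$ are uniformly bounded. Splitting the sum at $|h|=1/l$ gives
$$\sum_{h\ne0}|S_h|^{-2s}=2\Theta\,\phi(\omega)+O(1),\qquad\phi(\omega):=\frac{1-e^{-\omega}}\omega.$$
Hence all four entries of $A_0'$ equal $\Theta\phi(\omega)+O(1)$. The entries of $A'$ with $|\mu|=|\nu|=2$ are $O(\Theta R^{n+n'})$.

Now set
$$s\ell_2=\log(2\Theta)+v+2\pi im,\qquad m\in\mathbf N_0,$$
with $v$ in a compact set. If $m\,\mathrm{Im}(\omega)\ge0$, then $\mathrm{Re}(\ell_2)\ge\log\Theta$ for small $l$. The expansion (3) for $A'$ yields
$$\det(1-\xi\mathcal M_s)=1-\xi e^{-v}\phi(\omega)+o(1)\qquad(l\to0).\tag{8}$$
This holds uniformly in $m$, in bounded $\xi$, and in $L\ge L_0(l)$.

Fix a small $l$. For $m=0$ and $\omega=0$, (8) with $\xi=1$ has a real zero $v$ close to $0$. At this zero $\mathcal M_s$ has spectral radius $1$, again by (8). The trace of $\mathcal M_s^n$ is a sum of positive terms $e^{-sl_g}/(1-e^{-l_g})$ with $l_g\ge cn$. So for real $s'>s$ the spectral radius of $\mathcal M_{s'}$ is smaller than $1$. Thus $s$ is the largest real zero of $Z$, and the point lies on $\mathcal V_\delta$.

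Move $\omega$ from $0$ to $i$. Then let it run repeatedly through a positively oriented loop in $\mathbf H$ which encloses the zero $2\pi i$ of $\phi$ and no other zero. Apply Lemma 4.1 to the discs $|v-\log\phi(\omega)|\le1$. Each loop increases $\log\phi$ by $2\pi i$, which amounts to replacing $m$ by $m+1$. Lemma 4.1 also allows us to increase $L$.

We conclude that $\mathcal V_\delta$ contains points with fixed $s\in\Omega\cap\mathbf H$, fixed $p\in\mathcal R_1$, $L=m$ and $s\ell_2=u+2\pi im$, where $u$ is bounded and $m\to\infty$.

*Step 3: return to long generators.* Apply Lemma 4.2 and (7) in the variables $(s,p,u)\in(\Omega\cap\mathbf H)\times\mathcal P\times\mathbf C$. The image of the limit divisor contains a component of $\{\det(1-zA_0')=0\}$. This equation is monic in $1/z$. So the component has a point over every $(s,p)$ at which $A_0'$ is invertible.

Take $s_1=\frac12+\frac i2$ and the given $x\in\mathcal X_0$. As $\ell_1\to+\infty$ we have $A_0'\to1$. Hence $\mathcal V_\delta$ contains points $(s_1,x,\ell)$ with $z_2\to1$, $\mathrm{Re}(\ell_2)\to\infty$, and real $\ell_c\to\infty$ for $c\ne2$.

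Finally use (5) to shrink $\mathrm{Re}(s_1\ell_c)$, $c\ne2$, to a large constant $y$. During this deformation $Z=(1-z_2)^2+O(e^{-y})+o(1)$ by Lemma 2.2. Apply Lemma 4.1 to small discs around $z_2=1$. It follows that $\mathcal V_\delta$ reaches $\mathbf 0$. $\square$

### 5.4. *Proof of Theorem 1.1.*

Holomorphy of $Z^*$ is Lemma 2.1. By Lemmas 2.2 and 3.4 and the maximum principle, suitable nonzero multiples of $Z^*(-j+\sigma/w,x,w\mathbf 1+b)$ converge as $w\to+\infty$, locally uniformly in $\sigma\in\mathbf C$, to
$$\sigma^{-r}J(0,e^{-\sigma}\mathbf 1).\tag{9}$$
Up to a constant, $J(0,z\mathbf 1)$ equals
$$(1-z^2)^r\quad(j\ge1),\qquad(1-z)^r(1+z)^{r-1}(1-(2r-1)z)\quad(j=0).$$
So (9) does not vanish at $\sigma=0$. In particular $\{s=-j\}$ is not a component.

The function (9) has a real zero only for $j=0$, namely the simple zero $\log(2r-1)$. By (4), $w\delta$ is bounded. Hence for large $w$ the unique zero of $Z^*$ which corresponds to $\log(2r-1)$ is $\delta$.

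Now let $\mathcal V$ be any component, and take $x,b,w_k,s_k$ from Proposition 4.3. We may replace $\mathcal V$ by its complex conjugate. By Lemmas 2.2 and 3.3, $s_\infty$ is either not real or equal to some $-j$. In the second case put $\sigma_k:=w_k(s_k+j)$. After passing to a subsequence, one of the following four cases occurs.

(a) *$s_\infty\in\mathbf H$.* Then $\mathcal V$ reaches a cell by Lemma 5.4.

(b) *$|\sigma_k|\to\infty$.* The numbers $z_a=e^{-(s_k+j)(w_k+b_a)}$ are asymptotically equal. The polynomial $J(0,z\mathbf 1)$ has degree $2r$ and a nonzero constant term. So by Lemmas 2.2 and 3.4 the $z_a$ stay in a compact subset of $\mathbf C^*$. Thus $\mathrm{Re}(\sigma_k)$ is bounded, and we may assume that $\mathrm{Im}(\sigma_k)\to+\infty$. Then $\mathcal V$ reaches a cell by Lemma 5.5.

(c) *$\sigma_k\to\sigma_0\in\mathbf H$.* Then $u\to\sigma_0\mathbf 1$. Take a small disc around this point with $J(0,e^{-u})\neq0$ on its boundary, and rotate $\epsilon$ to the positive imaginary axis. By (6) and Lemma 4.1, the hypothesis of Lemma 5.6 holds. So $\mathrm{mult}(\mathcal V)=1$, and $\mathcal V$ reaches a cell if $r\ge3$.

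(d) *$\sigma_k$ has a real limit.* Then $s_k=\delta$ for large $k$, and $\mathcal V=\mathcal V_\delta$.

By Lemmas 5.2 and 5.3 we have $\mathrm{mult}(\mathcal V)=1$ in every case. This proves (i).

Let $r\ge3$. Then either $\mathcal V=\mathcal V_\delta$, or $\mathcal V$ reaches $\mathbf 0$ at $x$. In the second case $\mathcal V=\mathcal V_\delta$ by Proposition 5.7 and Lemma 5.3. Since $\mathcal V_\delta$ is invariant under conjugation, this proves (ii). $\square$

## 6. Resonances and cohomology

### 6.1. *Generic simplicity and monodromy.*

*Proof of Corollary* 1.2. Cover the zero set of $Z^*$ by countably many polydiscs on which it is the zero set of a Weierstrass polynomial in $s$. By Theorem 1.1 (i), the discriminants of these polynomials and the functions $Z^*(-j,\cdot)$ are not identically zero. Their zero sets meet $\mathcal R$ in a meagre set of measure zero.

Outside this set all zeros of $Z^*$ are simple and none of them lies at a point $-j$. These properties depend only on the image in $\mathcal T$. By the description in subsection 1.1, the resonances are then the zeros of $Z^*$ together with a simple resonance at $0$. $\square$

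*Proof of Corollary* 1.3. The set $\{Z^*=0,\ \partial_sZ^*\ne0\}$ is the complement of a proper analytic subset in an irreducible hypersurface. So it is connected. Its projection to $\mathcal U$ is locally biholomorphic. A path in this set from $(\delta,\tau)$ to $(s,\tau)$ gives the required continuation. $\square$

### 6.2. *The extension map.*

*Proof of Corollary* 1.4. We use the notation of [6], with $\lambda=s-\frac12$. Let $F_\lambda$ be the irreducible representation of $\mathrm{PSL}(2,\mathbf R)$ of dimension $2j+1$ if $s=-j$, and $F_\lambda:=0$ otherwise. The group $\Gamma$ is free, so its cohomology vanishes in degrees above one. Hence [6, Thm. 1.3, Lemma 4.11, Prop. 4.16] give
$$\mathrm{ord}_{\lambda}Z_S=\dim\mathrm{coker}(\mathrm{res})+\dim H^1(\Gamma,F_\lambda).\tag{10}$$
Here $\mathrm{res}$ restricts germs at $\lambda$ of holomorphic families of invariant hyperfunctions to the domain of discontinuity.

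Since $\Gamma$ is Zariski dense, $\dim H^1(\Gamma,F_\lambda)=m_j$ for $s=-j$. So for generic $\Gamma$, Corollary 1.2 shows that $\mathrm{coker}(\mathrm{res})$ has dimension at most one, and that it vanishes at the points $s=-j$.

It follows that multiplication by $\mu-\lambda$ annihilates $\mathrm{coker}(\mathrm{res})$. Thus for every germ $f_\mu$ we can write $(\mu-\lambda)f_\mu=\mathrm{res}_\mu(g_\mu)$, and then $(\mu-\lambda)\,\mathrm{ext}_\mu(f_\mu)=g_\mu$ is holomorphic. So $\mathrm{ext}$ has at most a simple pole at $\lambda$. By the same argument it has no pole at the points $s=-j$. According to [6, Def. 4.17], this means that $k(\lambda)\le1$.

The first formula of the corollary is now [6, Thm. 1.3 (iv)] with $k=1$. The second follows from (10) and [6, Cor. 4.21]. $\square$
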